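\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{setup}[thm]{Set-up}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\oK}{\overline{K}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tS}{\widetilde{S}}

\begin{document}

\title[The Hurwitz bound for surfaces in positive characteristic]{On wild automorphism groups of singular curves and the Hurwitz bound for surfaces in positive characteristic}
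\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a minimal surface of general type over an algebraically closed field of characteristic $p>0$. We prove that $\log|\Aut(S)|\le C_p(K_S^2)^{\theta_p}(1+b_1(S))^{1-\theta_p}$, where $p^{\theta_p}$ equals $2$ for $p\geq5$, the golden ratio for $p=3$, and the real root of $x^3=x^2+1$ for $p=2$. In every characteristic, simply connected surfaces attain this bound up to the value of $C_p$. This determines the order of growth in the analogue of the Hurwitz--Xiao theorem for surfaces of bounded irregularity. The main tool is an inequality for the additive functions on a non-smooth curve with a wild group action over a function field.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety of general type over an algebraically closed field $k$. Its automorphism group is finite, and one wants to know how large it can be in terms of the canonical volume. In characteristic $0$ the bound is linear. This is due to Hurwitz for curves, to Xiao \cite{Xia94, Xia95} for surfaces, and to Hacon--McKernan--Xu \cite{HMX13} in general. In characteristic $p$, Stichtenoth \cite{Sti73} found the correct order of growth for curves, which is quartic.

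Hacon--McKernan--Xu \cite[\S1]{HMX13} asked whether a polynomial bound holds in every dimension and characteristic. Surfaces in characteristic $p$ were studied by Ballico \cite{Bal93}, by Cai \cite{Cai00}, and recently by Zhong \cite{Zho26a, Zho26b}, who records the question as open for surfaces.

Singular curves are responsible for the difficulty. Q.~Liu and W.~Liu \cite{LL25} determined the cohomological representations of a finite group acting \emph{tamely} on a singular curve. They also recall that the automorphism group of a stable curve can be exponentially large \cite{vOpV07}, because it may act independently on different components. The generic fibre of a fibred surface is irreducible, but in characteristic $p$ it may have a cusp. A \emph{wild} group acting on such a curve is not bounded by any function of the genus (Rosenlicht \cite{Ros55}; see also \cite{Rus70}).

In this paper we analyse these wild actions through their pluricanonical representations, and deduce a Hurwitz bound for surfaces. Put
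\begin{equation}\label{eq: theta}
b=\begin{cases}3&\text{if }p=2,\\ 2&\text{if }p=3,\\ 1&\text{if }p\geq5,\end{cases}
\qquad \lambda_p^{\,b}=\lambda_p^{\,b-1}+1\quad(\lambda_p>1),\qquad \theta_p=\frac{\log\lambda_p}{\log p}.
\end{equation}
Thus $\theta_2=0.551\ldots$, $\theta_3=0.438\ldots$, and $\theta_p=\log2/\log p$ for $p\geq5$.

\begin{thm}[{= Theorem~\ref{thm: upper}}]\label{thm: A}
For every prime $p$ there is a constant $C_p$ such that each minimal surface $S$ of general type in characteristic $p$ satisfies
\[
\log|\Aut(S)|\le C_p\,(K_S^2)^{\theta_p}\cdot\min\{1+b_1(S),\,K_S^2\}^{1-\theta_p}.
\]
\end{thm}

No assumption is made on the geometry of $S$ or on the structure of the group. The exponent is the correct one for every $p$.

\begin{thm}[{= Corollary~\ref{cor: sharp}}]\label{thm: B}
Fix $k$ of characteristic $p$ and an integer $\beta\geq0$. Let $A(v)$ be the largest order of $\Aut(S)$ among minimal surfaces of general type over $k$ with $K_S^2\le v$ and $b_1(S)\le\beta$. There are $c,C>0$, depending only on $p$ and $\beta$, such that for all large $v$
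\[
\exp(c\,v^{\theta_p})\le A(v)\le\exp(C\,v^{\theta_p}).
\]
\end{thm}

In particular, the question of Hacon--McKernan--Xu has a negative answer. The lower bound adapts an idea of Abramovich--Voloch \cite{AV96}. They produced many rational points on curves $x-a(t)x^p=y^p$ from periodic orbits of exponents under multiplication by $p$, and the growth rate for $p\geq5$ is already visible in their count of points. The larger part of the work lies in the upper bound, and in identifying the exponents for $p=2,3$.

We explain where these exponents come from. By Section~\ref{sec: reduction}, it is enough to bound a $p$-group $T$ acting on the generic fibre $C$ of a fibration, over the function field $K$ of the base. If $T$ is large, it acts by translations, and a pluricanonical representation of $T$ contains a space $M$ of additive functions that generates the function field of $C$. We attach to $M$ a decreasing sequence $h_0,h_1,\dots$, where $h_0$ is the rank of $T$ and $h_j$ measures the size of $T$ at scale $p^j$. We also attach a filtration $M=M_0\supset M_1\supset\cdots$, defined by Frobenius.

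\begin{thm}[{= Theorem~\ref{thm: recursion}}]
For all $j\geq0$,
\[
\sum_{i\geq0}\dim_K(M_i/M_{i+1})\,(h_{j+i}-h_{j+i+1})\le h_j.
\]
\end{thm}

The proof uses Wronskians of Hasse derivatives, as in Schmidt \cite{Sch39} and St\"ohr--Voloch \cite{SV86}. The dimension vectors $(2)$, $(2,1)$ and $(2,1,1)$ give
\[
h_j\le2h_{j+1},\qquad h_j\le h_{j+1}+h_{j+2},\qquad h_j\le h_{j+1}+h_{j+3}.
\]
Since $C$ has genus at least $2$, the first vector cannot occur for $p\le3$, and the second cannot occur for $p=2$. This accounts for \eqref{eq: theta}. The geometry of $S$ enters through a bound on $h_j$ for large $j$.

We do not know whether the dependence on $b_1(S)$ in Theorem~\ref{thm: A} is necessary. Without a restriction on $b_1(S)$, our results place the maximum of $\log|\Aut(S)|$ between constant multiples of $(K_S^2)^{\theta_p}$ and $K_S^2$.

\medskip
\noindent{\bf Notation and Conventions.}
\begin{itemize}
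\item The field $k$ is algebraically closed of characteristic $p>0$.
\item $S$ is a minimal smooth projective surface of general type over $k$. We write $v=K_S^2$ and $b_1(S)=2\dim\mathrm{Alb}(S)$.
\item $\Aut(S)$ is the abstract group of automorphisms. It equals $\Aut_k(k(S))$, and it is finite \cite{ML78}.
\item Constants implied by $O(\cdot)$ depend only on $p$. A quantity is \emph{polynomially bounded} in $x_1,\dots,x_n\geq1$ if it is at most $(2x_1\cdots x_n)^{O(1)}$.
\item The \emph{genus} of a regular projective curve $C$ over a field is $h^1(C,\sO_C)$.
\end{itemize}

\section{Preliminaries}

\subsection{Results from the literature}\label{sec: known}
We shall use the following three theorems.
\begin{enumerate}
\item[(E)] (Ekedahl \cite{Eke88}) The system $|5K_S|$ is base point free and embeds the canonical model of $S$. Moreover $H^1(S,mK_S)=0$ for $m\geq3$.
\item[(S)] (Stichtenoth \cite{Sti73}) A smooth projective curve of genus $g\geq2$ over an algebraically closed field has $O(g^4)$ automorphisms.
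\item[(M)] (Moret\'o \cite{Mor06}) If the order of every element of a finite group $G$ has at most $n$ distinct prime factors, then the number of primes dividing $|G|$ is bounded by a universal polynomial in $n$.
\end{enumerate}
By (E), we have $h^0(5K_S)\le25v+2$, and a general member of $|5K_S|$ is a smooth connected curve of genus $15v+1$. To complement (S), note that a group acting faithfully on a smooth curve of genus $1$ and preserving a set of $n\geq1$ points has order at most $24n$. Theorem (M) depends on the classification of finite simple groups, and is used only in Corollary~\ref{cor: tame}.

\subsection{Heights of rational functions}
For $f\in k(S)$ put $\hgt(f)=K_S\cdot(f)_\infty$. Since $K_S$ is nef, $\hgt(f+g)$ and $\hgt(fg)$ are at most $\hgt(f)+\hgt(g)$. Also $\hgt(1/f)=\hgt(f)$, and nonconstant functions have positive height.

\begin{lem}\label{lem: height}
Let $t,u,f\in k(S)$ have height at most $h$, with $t,u$ algebraically independent.
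\begin{enumerate}
\item We have $[k(S):k(t,u)]\le(t)_\infty\cdot(u)_\infty\le2h^2$. The second inequality holds for any two functions of height at most $h$.
\item The irreducible relation $G(t,u,f)=0$ has degree at most $6h^2$.
\item Suppose that $f$ is separable over $k(t,u)$. Then its Hasse derivatives $\partial^{(\alpha)}f$ with respect to $(t,u)$ lie in $k[t,u,f,1/G_f]$. Their heights are polynomially bounded in $h$ and $1+|\alpha|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The polar divisors $D_1,D_2$ are nef, which gives the first inequality. Put $a_i=K_S\cdot D_i$. The Hodge index theorem gives $(a_2D_1+a_1D_2)^2\,v\le(2a_1a_2)^2$, so $D_1\cdot D_2\le2a_1a_2$.

(2) By (1), the degree of $G$ in each variable is at most $2h^2$.

(3) This is Eisenstein's argument. Put $\delta=G_f(t,u,f)\neq0$. Divide the equation $G(t+\delta^2X_1,u+\delta^2X_2,f+\delta Y)=0$ by $\delta^2$. It becomes
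\[
Y=\sum_{2i+2j+l\geq2}c_{ijl}X_1^iX_2^jY^l,
\]
where the $c_{ijl}$ are polynomials in $t,u,f$ of degree at most $e=3(\deg G)^2$. For $\alpha\neq0$, the coefficient of $X^\alpha$ in the solution $Y$ is $\delta^{2|\alpha|-1}\partial^{(\alpha)}f$. By induction on $|\alpha|$, it is a polynomial in $t,u,f$ of degree at most $(2|\alpha|-1)e$.
\end{proof}

\section{Reduction to the generic fibre of a fibration}\label{sec: reduction}

Write $E=k(S)$. If $x_0\in H^0(5K_S)$ is a common eigenvector of a subgroup of $\Aut(S)$, we put
\[
V=x_0^{-1}H^0(5K_S)\subset E.
\]
This space is stable under the subgroup and generates $E$. Its elements have height at most $5v$.

\subsection{Groups preserving two pencils}

\begin{prop}\label{prop: two pencils}
Let $\Gamma\subseteq\Aut(S)$ have a common eigenvector $x_0\in H^0(5K_S)$. Suppose that $\Gamma$ preserves $k+kt$ and $k+ku$, where $t,u\in E$ are algebraically independent of height at most $h$. Then $|\Gamma|$ is polynomially bounded in $v$ and $h$.
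\end{prop}

\begin{proof}
We construct enough invariants of bounded degree from Taylor expansions. Let $Q\le2h^2$ be the inseparable degree of $E/k(t,u)$. The vector space $V'=\{f^Q\mid f\in V\}$ generates $E^Q$, and its elements are separable over $k(t,u)$. By Lemma~\ref{lem: height}(3), there is a $\Gamma$-stable dense open set $U\subset S$ on which $t$, $u$ and all $\partial^{(\alpha)}f$ with $f\in V'$ are regular. We may assume that $V'$ separates the points of $U$.

For $\xi=(x,a_1,a_2)\in U\times\GG_m^2$, consider the homomorphism
\[
\tau_\xi\colon k[t,u,V']\to k[[X_1,X_2]],\qquad
f\mapsto\sum_\alpha(\partial^{(\alpha)}f)(x)\,(a_1X_1)^{\alpha_1}(a_2X_2)^{\alpha_2}.
\]
It sends $t$ to $t(x)+a_1X_1$ and $u$ to $u(x)+a_2X_2$. Its source is algebraic over $k[t,u]$, so it is injective and extends to the fraction field.

For $f,f'\in V'$ and any $\xi,\xi'$, put $y=\tau_\xi(f)-\tau_{\xi'}(f')$. By Lemma~\ref{lem: height}(2) and a resultant, $y$ satisfies a nonzero relation $G(X_1,X_2,y)=0$ of degree less than some $e$ that is polynomially bounded in $v,h$. If $y\neq0$, we may assume $G(X_1,X_2,0)\neq0$, and $y$ divides this polynomial. Hence
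\begin{equation}\label{eq: zero estimate}
\tau_\xi(f)\equiv\tau_{\xi'}(f')\bmod(X_1,X_2)^e\quad\Longrightarrow\quad\tau_\xi(f)=\tau_{\xi'}(f').
\end{equation}
In particular, $\Psi(\xi)=\tau_\xi(V')\bmod(X_1,X_2)^e$ has constant dimension, and $\Psi$ is a morphism from $U\times\GG_m^2$ to a Grassmannian.

Let $\sigma\in\Gamma$, with $\sigma^*t\in c_1t+k$ and $\sigma^*u\in c_2u+k$. Put $\sigma\xi=(\sigma x,c_1a_1,c_2a_2)$. Then $\tau_\xi\circ\sigma^*=\tau_{\sigma\xi}$, so $\Psi$ is $\Gamma$-invariant.

The fibres of $\Psi$ are finite. Indeed, if $\Psi(\xi)=\Psi(\xi')$, then $\tau_\xi(V')=\tau_{\xi'}(V')$ by \eqref{eq: zero estimate}. So on $E^Q$ the maps $\tau_\xi$ and $\tau_{\xi'}$ differ by an element of the finite group $\Aut_k(E^Q)\cong\Aut(S)$. Moreover $\xi'$ is determined by the values of $\tau_{\xi'}$ on $V'$, $t^Q$ and $u^Q$.

Therefore four of the ratios of Pl\"ucker coordinates of $\Psi$ are algebraically independent. They are $\Gamma$-invariant. Each has the form $g\,a_1^ia_2^j$ with $g\in E$, where $\hgt(g)$, $|i|$ and $|j|$ are polynomially bounded by Lemma~\ref{lem: height}(3). Their polar divisors on $S\times\PP^1\times\PP^1$ are nef, and the intersection number of these four divisors is polynomially bounded by Lemma~\ref{lem: height}(1). This number bounds the degree of $E(a_1,a_2)$ over the field generated by the four invariants, hence it bounds $|\Gamma|$.
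\end{proof}

\begin{cor}\label{cor: tame}
The prime-to-$p$ part of $|\Aut(S)|$ is at most $\exp\big(O((\log2v)^{c})\big)$ for some constant $c$.
\end{cor}

\begin{proof}
An abelian subgroup of order prime to $p$ acts diagonally on $H^0(5K_S)$. So $V$ contains two algebraically independent eigenfunctions, and the subgroup has order $(2v)^{O(1)}$ by Proposition~\ref{prop: two pencils}.

Let $\ell\neq p$ be a prime, and let $A$ be a maximal abelian normal subgroup of a Sylow $\ell$-subgroup. Then $A$ is its own centralizer there, so the Sylow subgroup has order at most $|A|^{1+\log_2|A|}=\exp(O(\log^22v))$. Finally, the order of any element of $\Aut(S)$ has $O(\log2v)$ prime factors. Now apply (M).
\end{proof}

\subsection{The case of $p$-groups}

\begin{setup}\label{setup: fibration}
Let $P\subseteq\Aut(S)$ be a $p$-group. It acts unipotently on $H^0(5K_S)$.
\begin{itemize}
\item Choose a $P$-fixed section $x_0\neq0$, and $f_1\in V\setminus k$ fixed by $P$ modulo $k$.
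\item $K=k(B)$ is the algebraic closure of $k(f_1)$ in $E$, where $B$ is a smooth projective curve. It is stable under $P$.
\item $T$ is the kernel of $P\to\Aut(B)$.
\item $\varepsilon\colon\tS\to S$ is the minimal resolution of the map $S\dashrightarrow B$. We write $\pi\colon\tS\to B$ for the resulting fibration and put $\sL=\varepsilon^*\omega_S$. The group $P$ acts on $\tS$ and on $\sL$.
\item $C$ is the generic fibre of $\pi$, $g$ is its genus, and $d=\deg\sL|_C\geq1$.
\item $\gamma$ is the least degree of a nonconstant function on $B$.
\end{itemize}
\end{setup}

The curve $C$ is regular and geometrically integral over $K$ \cite[Chapter~7]{Bad01}, but it need not be smooth.

\begin{lem}\label{lem: numerics}
We have $d\le2g-2\le6d$, $\ d\gamma\le5v$, $\ \gamma\le1+b_1(S)$, and $g(B)\le15v+1$.
\end{lem}

\begin{proof}
Let $D\subset S$ be the image of a general fibre, and let $m_i$ be its multiplicities at the centres of the blow-ups. Then $2g-2=d+\sum m_i$ and $D^2=\sum m_i^2$. The curve $D$ is nef and is contained in a member of $|5K_S|$, so $D^2\le5d$. This proves the first assertion.

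For $f\in K$ we have $\hgt(f)=d\deg_Bf$. Taking $f=f_1$ gives $d\gamma\le5v$. Next, $\gamma\le1+g(B)\le1+b_1(S)$. Finally, a general member of $|5K_S|$ dominates $B$.
\end{proof}

\begin{prop}\label{prop: p-group}
The order $|P|$ is polynomially bounded in $v$ and $|T|$.
\end{prop}

\begin{proof}
The group $A=P/T$ acts faithfully on $B$. It preserves the polar divisor $Z\neq0$ of a general element of $V\cap K$, and $\deg Z\le5v$. If $g(B)\geq1$, we conclude by Section~\ref{sec: known} and Lemma~\ref{lem: numerics}.

Suppose that $B=\PP^1$. Choose a coordinate $t$ on which $A\subset k$ acts by translations; then $\hgt(t)=d\le5v$. Put $N=5v|T|$. We may assume $|A|>N$. Then $Z$ is supported at $\infty$, so $V\cap K$ consists of polynomials in $t$ of degree at most $5v$.

Choose $u\in V\setminus K$ fixed modulo $V\cap K$, and write $\sigma u=u+\varphi_\sigma$. The additive group $T'=\{\varphi_\sigma\mid\sigma\in T\}$ is stable under $P$, since $T$ is normal. The polynomial $R(X)=\prod_{\varphi\in T'}(X+\varphi)$ is additive, so $z=R(u)$ satisfies $\sigma z=z+R(\varphi_\sigma)$. Thus $z$ is fixed by $T$, and $\chi_a=az-z$ defines a cocycle of $A$. Its values are polynomials in $t$ of degree at most $N$.

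Let $\chi$ be the polynomial of degree less than $|A|$ with $\chi(a)=\chi_a(0)$ for $a\in A$. By the cocycle identity, the equality
\[
\chi(t+a)-\chi(t)=\chi_a(t)
\]
holds for all $t\in A$, hence identically. It follows that $\chi(t+X)-\chi(t)$ has degree at most $N$ in $t$, because this holds for $|A|$ values of $X$.

Let $t^e$ occur in $\chi$, where $e>1$ is not a power of $p$, and let $e'$ be the largest power of $p$ dividing $e$. Then $\binom e{e'}\neq0$ in $k$ and $e'\le e/2$. So $e-e'\le N$, and $e\le2N$. Therefore $\chi$ is the sum of an additive polynomial and a polynomial $\chi^\flat$ of degree at most $2N$.

The function $u'=z-\chi^\flat(t)$ now satisfies $\sigma u'-u'\in k$ for all $\sigma\in P$. It is transcendental over $K$, and its height is polynomially bounded in $v$ and $|T|$. Apply Proposition~\ref{prop: two pencils} to $t$ and $u'$.
\end{proof}

\section{Wild actions on singular curves}\label{sec: wild}

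\begin{setup}
This section does not involve the surface $S$.
\begin{itemize}
\item $K$ is a function field of one variable over $k$, and $t\in K\setminus K^p$.
\item $C$ is a regular, geometrically integral projective curve over $K$, with genus $g$ and function field $E$.
\item $T$ is a finite subgroup of $\Aut_K(E)$.
\item $\Lambda=\{f\in E\mid\sigma f-f\in K\text{ for all }\sigma\in T\}/K$ is the $K$-vector space of \emph{additive functions}. We put $\langle\sigma,f\rangle=\sigma f-f$.
\item $F\colon\Lambda\to\Lambda$ is the $p$-th power map. For a subspace $M$, the symbol $F^iM$ denotes the $K$-span of the $F^if$ with $f\in M$.
\end{itemize}
All subspaces of $\Lambda$ considered below are finite dimensional.
\end{setup}

The pairing is additive in $\sigma$, and $\langle\sigma,Ff\rangle=\langle\sigma,f\rangle^p$. Since $E/K$ is separable, $F^i$ takes a basis of $M$ to a basis of $F^iM$. A nonzero $f\in\Lambda$ is transcendental over $K$, so $f,Ff,F^2f,\dots$ are linearly independent.

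\subsection{The size of the group at different scales}

\begin{defn}
For $M\subset\Lambda$ and $j\geq0$, let $W_j(M)\subset M^\vee$ be the $k$-span of the linear forms $t^e\langle\sigma,\cdot\rangle$ with $\sigma\in T$ and $0\le e<p^j$. Put
\[
H_j(M)=p^{-j}\dim_kW_j(M).
\]
\end{defn}

\begin{lem}\label{lem: H}
\begin{enumerate}
\item $H_j(M)$ is nondecreasing in $M$ and nonincreasing in $j$.
\item $H_j(M+M')-H_j(M)\le H_j(M')-H_j(M\cap M')$.
\item $H_{j+i}(F^iM)=H_j(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
Restriction to a subspace is surjective on $W_j$, and $W_{j+1}(M)$ is the sum of the $p$ spaces $t^{ep^j}W_j(M)$ with $0\le e<p$. This gives (1).

For (2), restriction to $M'$ embeds the kernel of $W_j(M+M')\to W_j(M)$ in the kernel of $W_j(M')\to W_j(M\cap M')$.

For (3), use a basis of $M$ and its image under $F^i$ to identify both dual spaces with $K^n$. The $t^e$ with $e<p^i$ form a basis of $K$ over $K^{p^i}$, so
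\begin{equation}\label{eq: twist}
W_{j+i}(F^iM)=\bigoplus_{0\le e<p^i}t^e\,W_j(M)^{(p^i)},
\end{equation}
where the superscript denotes coordinatewise $p^i$-th powers.
\end{proof}

The next lemma says that little is lost on restricting to a hyperplane that is far from being defined over $K^{p^i}$.

\begin{lem}\label{lem: Wronskian}
Let $i\geq1$ and let $\Pi\subset F^iM$ be a hyperplane. Put $M'=\{f\in M\mid F^if\in\Pi\}$ and $\kappa=\dim M/M'$. Then $\kappa\le p^i$, and
\[
\kappa\,\big(H_{j+i}(F^iM)-H_{j+i}(\Pi)\big)\le H_j(M)-H_j(M').
\]
\end{lem}

\begin{proof}
Choose a basis $f_1,\dots,f_n$ of $M$ whose last $n-\kappa$ members span $M'$, and identify $(F^iM)^\vee$ with $K^n$. Then $\Pi$ is the kernel of a form $\nu=(\nu_1,\dots,\nu_\kappa,0,\dots,0)$. By the definition of $M'$, the elements $\nu_1,\dots,\nu_\kappa$ are linearly independent over $K^{p^i}$. In particular $\kappa\le p^i$.

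Put $Z=W_{j+i}(F^iM)\cap(K^\kappa\times0)$ and $Z_0=Z\cap K\nu$. These are the kernels of restriction to $F^iM'$ and to $\Pi$. By Lemma~\ref{lem: H}(3), we must prove that $\kappa\dim_kZ_0\le\dim_kZ$.

The Hasse derivatives $D^{(e)}$ with respect to $t$, for $0\le e<p^i$, are $K^{p^i}$-linear. Acting coordinatewise, they preserve $Z$ by \eqref{eq: twist}. They also form a $K$-basis of $\mathrm{End}_{K^{p^i}}(K)$. Since the $\nu_a$ are independent over $K^{p^i}$, it follows that the vectors $D^{(e)}\nu$ span $K^\kappa\times0$ over $K$.

Let $e_1<\dots<e_\kappa$ be the indices $e$ for which $D^{(e)}\nu$ is not in the $K$-span of the preceding vectors. By the Leibniz rule, $D^{(e)}(c\nu)$ equals $cD^{(e)}\nu$ modulo that span. Hence the $k$-linear map
\[
Z_0^{\oplus\kappa}\to Z,\qquad(z_1,\dots,z_\kappa)\mapsto\sum_aD^{(e_a)}z_a
\]
is injective.
\end{proof}

\subsection{The fundamental inequality}
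For $M\subset\Lambda$ put
\[
M_i=\{f\in M\mid Ff,\dots,F^if\in M\},\qquad\kappa_i=\dim M_i/M_{i+1},\qquad h_j=H_j(M).
\]
If $M_i=M_{i+1}$, then $M_i$ is stable under $F$, hence zero. So $\kappa_i\geq1$ whenever $M_i\neq0$.

\begin{thm}\label{thm: recursion}
Suppose that $\dim(M+FM)=\dim M+1$. Then $\kappa_i\le p^{i+1}$, and for all $j\geq0$
\begin{equation}\label{eq: recursion}
\sum_{i\geq0}\kappa_i\,(h_{j+i}-h_{j+i+1})\le h_j.
\end{equation}
\end{thm}

\begin{proof}
Suppose that $M_i\neq0$. The space $F^{i+1}M_i$ is contained in $FM$ but not in $M$. Hence $M+F^{i+1}M_i=M+FM$, and $\Pi=M\cap F^{i+1}M_i$ is a hyperplane of $F^{i+1}M_i$. Put $J=j+i+1$. By Lemma~\ref{lem: H},
\[
h_{j+i}=H_J(FM)\le H_J(M+F^{i+1}M_i)\le h_J+H_J(F^{i+1}M_i)-H_J(\Pi).
\]
We have $\{f\in M_i\mid F^{i+1}f\in\Pi\}=M_{i+1}$. So Lemma~\ref{lem: Wronskian} gives $\kappa_i\le p^{i+1}$ and
\[
\kappa_i\,(h_{j+i}-h_{j+i+1})\le H_j(M_i)-H_j(M_{i+1}).
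\]
Now sum over $i$.
\end{proof}

\subsection{The rank of the group}

\begin{defn}
A subspace $M\subset\Lambda$ is \emph{admissible} if $\dim(M+FM)=\dim M+1$ and $M$ generates $E$ as a field over $K$.
\end{defn}

\begin{lem}\label{lem: genus}
If $M$ is admissible of dimension $n$, then
\[
2g-2\le p^{n-1}\big((n-1)p-n-1\big).
\]
In particular, $g\geq2$ implies $n\geq b+1$, with $b$ as in \eqref{eq: theta}.
\end{lem}

\begin{proof}
Lift a basis of $M$ to $f_1,\dots,f_n\in E$. A basis of $M\cap FM$ gives $n-1$ relations
\[
\sum_a\alpha_{ca}f_a^p=\sum_a\beta_{ca}f_a+\beta_{c0},
\]
where the matrix $(\alpha_{ca})$ has rank $n-1$. The corresponding hypersurfaces of degree $p$ in $\PP^n_K$ have a single common geometric point at infinity. So they meet in a complete intersection curve $C'$, and $C$ is the normalization of a reduced component of $C'$. Thus $g\le h^1(\sO_{C'})$, which is the stated inequality. Its right side is at most $0$ if $n=1$, if $n=2$ and $p\le3$, and if $n=3$ and $p=2$.
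\end{proof}

\begin{lem}\label{lem: minimal}
Suppose that $g\geq2$, and let $M$ be a minimal admissible subspace. Then $\kappa_0\geq2$, and $T$ is an elementary abelian $p$-group of rank $h_0$.
\end{lem}

\begin{proof}
Suppose that $\kappa_0=1$. Since $\dim M\geq2$, we have $M_1\neq0$, so $M_1\subsetneq M_1+FM_1\subseteq M$. Then $M_1+FM_1=M$ and $M_1$ is admissible, a contradiction.

As $M$ generates $E$, the homomorphism $T\to M^\vee$ is injective, so $T$ is elementary abelian. Let $N$ be the kernel of the surjection $T\otimes_{\FF_p}k\to W_0(M)$. We must show that $N=0$.

Let $\sum\sigma_a\otimes c_a\in N$. The form $z=\sum c_a\langle\sigma_a,\cdot\rangle$ on $FM$ vanishes on the hyperplane $M\cap FM$. In the coordinates of the proof of Lemma~\ref{lem: Wronskian}, $z$ is therefore a multiple of $\nu$. But $z$ has coordinates in $K^p$, while $\nu_1,\nu_2$ are independent over $K^p$. So $z=0$. Taking $p$-th roots gives $\sum\sigma_a\otimes c_a^{1/p}\in N$. Hence $N$ is stable under Frobenius, and so it is spanned by $N\cap T=0$.
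\end{proof}

\begin{cor}\label{cor: rank}
There are numbers $g_0$ and $\lambda_p'\in(1,\lambda_p)$, depending only on $p$, with the following property. Suppose that $g\geq2$ and that $M^0\subset\Lambda$ is admissible. Then for every $J\geq0$,
\[
\log_p|T|\le\lambda_p^{J+4}H_J(M^0).
\]
If $g>g_0$, the same holds with $\lambda_p'$ in place of $\lambda_p$.
\end{cor}

\begin{proof}
Take a minimal admissible $M\subseteq M^0$. The differences $h_{j}-h_{j+1}$ are nonnegative, so \eqref{eq: recursion} remains true when the $\kappa_i$ are decreased. Using $\kappa_0\geq2$, we obtain the following inequalities for all $j$.
\[
\begin{array}{l|l|l}
\text{hypothesis}&\text{inequality}&\text{rate}\\ \hline
\kappa_0\geq3&h_j\le\frac32h_{j+1}&3/2\\
\kappa_1\geq2&h_j\le2h_{j+2}&\sqrt2\\
M_{a-1}\neq0&h_j\le h_{j+1}+h_{j+a}&\text{the root }\rho>1\text{ of }\rho^a=\rho^{a-1}+1
\end{array}
\]
We use the last line only for $a\le4$. Suppose that one of these inequalities holds with rate $\rho$. Then $h_j\le\rho^{J+4-j}h_J$ for all $j\le J+4$. Indeed, this is clear for $j\geq J$, and follows by descending induction for $j<J$. By Lemma~\ref{lem: minimal},
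\[
\log_p|T|=h_0\le\rho^{J+4}H_J(M^0).
\]

Suppose that $\kappa_0\geq3$, or $\kappa_1\geq2$, or $M_b\neq0$. Then we can take $\rho<\lambda_p$. For the first case, note that $\kappa_0\le p$ forces $p\geq3$, so that $\lambda_p>3/2$. For the second, $\lambda_p\geq\lambda_2>\sqrt2$. For the third, take $a=b+1$. Let $\lambda_p'$ be the largest of these rates that can occur for $p$.

In the remaining case $\kappa_0=2$, $\kappa_1\le1$ and $M_b=0$. Then $\dim M=O(1)$, so $g=O(1)$ by Lemma~\ref{lem: genus}. This defines $g_0$. The same lemma gives $\dim M\geq b+1$. Since $b\le3$, this forces $M_{b-1}\neq0$, and we can take $\rho=\lambda_p$.
\end{proof}

\section{The Hurwitz bound for surfaces}

We return to Set-up~\ref{setup: fibration}. Choose $t\in K$ of degree $\gamma$. By minimality of $\gamma$ we have $t\notin K^p$, so Section~\ref{sec: wild} applies to $K$, $t$, $C$ and $T$. Let $\tC$ be the normalization of $C_{\oK}$.

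\subsection{The pluricanonical representation}

\begin{prop}\label{prop: admissible}
Suppose that $\tC\cong\PP^1_{\oK}$ and $|T|>40pd$. Let $p^n$ be the least power of $p$ with $p^n\geq20d$. Then there is an admissible $M^0\subset\Lambda$ such that for all $j\geq0$
\[
H_j(M^0)\le O(v/p^j)+(n+1)\gamma.
\]
\end{prop}

\begin{proof}
\emph{Step 1: construction of $M^0$.} Choose a coordinate $w$ on $\tC$ such that the $p$-group $T$ acts by translations. The points of $\tC$ over the singular locus form a $T$-stable set of at most $2g\le8d$ points. The zeros of $x_0$ form a nonempty $T$-stable set of at most $5d$ points. Both sets are therefore contained in $\{\infty\}$.

Let $m$ be the least integer such that $N:=5md\geq p^n+2g$. Then $N<p^n+13d<2p^n$. In particular $N<p^{n+1}$, $N<|T|$ and $m\le8p$. Put
\[
R=x_0^{-m}H^0(C,\sL^{5m})\subset E.
\]
The singularity of $C_{\oK}$ has $\delta$-invariant $g$, so its conductor contains all functions vanishing to order $2g$ at $\infty$. Hence
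\[
\oK[w]_{\le N-2g}\subseteq R\otimes_K\oK\subseteq\oK[w]_{\le N}.
\]

Let $f\in\oK[w]_{\le N}$ be such that $\sigma f-f$ is constant for all $\sigma\in T$. Then $f(w+X)-f(w)-f(X)+f(0)$ vanishes for $|T|>N$ values of $X$, hence identically. So these $f$ are exactly the linear combinations of $1,w,w^p,\dots,w^{p^n}$, and they all lie in $R\otimes\oK$.

Define $M^0=\Lambda\cap(R/K)$. Its formation commutes with extension of scalars, so $M^0\otimes\oK$ has basis $w,\dots,w^{p^n}$. Therefore $M^0$ generates $E$, and $M^0+FM^0$ has dimension $n+2$. Thus $M^0$ is admissible.

\medskip
\emph{Step 2: slopes.} Put $\sE=\pi_*\sL^{5m}$ and $\sE(1)=\sE\otimes t^*\sO_{\PP^1}(1)$. By (E) and the Leray spectral sequence, $H^1(B,\sE)=0$. So all summands of $t_*\sE$ have degree at least $-1$, and $\sE(1)$ is globally generated.

Let $\sG$ be the first step of the Harder--Narasimhan filtration of $\sE$, and let $Y\in|\sL^5|$ be general. Then $Y$ is a general hyperplane section of the canonical model, so it is smooth and connected. The map $Y\to B$ has degree $5d$. It is separable, because $Y$ meets a fixed general fibre transversally at smooth points. Hence $\pi^*\sG|_Y$ is semistable. It maps nontrivially to $\sL^{5m}|_Y$, so $5d\,\mu(\sG)\le25mv$. As $\gamma\le5v/d$, every subsheaf of a direct sum of copies of $\sE(1)$ has slope at most $10mv/d$.

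\medskip
\emph{Step 3: the augmentation ideal.} The group $T$ acts $\sO_B$-linearly on $\sE$. Let $\sI\subset\mathcal{E}nd(\sE)$ be the subsheaf generated by the sections $\sigma-1$. Let $\sI_2\subset\sI$ be generated by the products $(\sigma-1)(\sigma'-1)$, and let $\sV$ be $\sI/\sI_2$ modulo torsion. These three sheaves are globally generated.

Since $|T|>N$, the operators $\sigma-1$ on $\oK[w]_{\le N}$ span the same space as the Hasse derivatives $\partial_w^{(e)}$ with $1\le e\le N$, by the Vandermonde determinant. Unless $e$ is one of $1,p,\dots,p^n$, the operator $\partial_w^{(e)}$ is a scalar multiple of a product of two others. Hence
\[
\rk\sI\le N,\qquad\rk\sV\le n+1.
\]
Evaluation on generating sections of $\sE(1)$ embeds $\sI$ in a direct sum of copies of $\sE(1)$. By Step 2, and because $\deg\sI_2\geq0$,
\[
\deg\sV\le\deg\sI\le N\cdot10mv/d=50m^2v.
\]

\medskip
\emph{Step 4: counting sections.} The operators in the generic fibre $\sI_K$ act on $R$ and kill $K$. They induce linear forms on $M^0$, and products of two of them induce zero. We obtain a $K$-linear map $\sV_K\to(M^0)^\vee$ that sends $\sigma-1$ to $\langle\sigma,\cdot\rangle$. Thus $W_j(M^0)$ lies in the image of $H^0(B,\sV\otimes t^*\sO(p^j-1))$. A globally generated bundle on a curve satisfies $h^0\le\deg+\rk$. Therefore
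\[
\dim_kW_j(M^0)\le50m^2v+(n+1)\gamma p^j.\qedhere
\]
\end{proof}

\subsection{The upper bound}

\begin{thm}\label{thm: upper}
We have $\log|\Aut(S)|=O\big(v^{\theta_p}\min\{1+b_1(S),v\}^{1-\theta_p}\big)$.
\end{thm}

\begin{proof}
Apply Set-up~\ref{setup: fibration} to a Sylow $p$-subgroup $P$. Any fixed power of $\log2v$ is $O(v^{\theta_p})$. By Corollary~\ref{cor: tame}, Proposition~\ref{prop: p-group} and Lemma~\ref{lem: numerics}, it is therefore enough to prove
\begin{equation}\label{eq: T}
\log|T|=O(v^{\theta_p}\gamma^{1-\theta_p}).
\end{equation}
The group $T$ acts faithfully on $\tC$ and preserves the zeros of $x_0$. If $\tC$ has positive genus, then $|T|=O(v^4)$ by Section~\ref{sec: known}. So we may assume that $\tC\cong\PP^1$ and $|T|>40pd$.

Take $M^0$ and $n$ as in Proposition~\ref{prop: admissible}, and let $J\geq0$ be least with $p^J\geq5v/\gamma$. Then
\[
H_J(M^0)=O((n+1)\gamma),\qquad\lambda_p^J=O\big((v/\gamma)^{\theta_p}\big).
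\]
We have $g\geq2$ by Lemma~\ref{lem: numerics}, so Corollary~\ref{cor: rank} applies. If $g\le g_0$, then $d=O(1)$ and $n=O(1)$, so $\log|T|=O(\lambda_p^J\gamma)$. If $g>g_0$, we use $d\le5v/\gamma\le p^J$, which gives $n\le J+O(1)$. Then
\[
\log|T|=O\big((J+1)(\lambda'_p)^J\gamma\big)=O(\lambda_p^J\gamma).
\]
In both cases \eqref{eq: T} follows.
\end{proof}

\section{Surfaces with many automorphisms}

Let $b$ be as in \eqref{eq: theta}, and put $q=p^b$ and $n=p^{b-1}$. For a large integer $\ell$ put
\[
c=q-p+1,\qquad N=c\,\frac{p^\ell-1}{p-1}.
\]
Since $c\equiv1-p\bmod q$, we have $N=1+qm$ for an integer $m\geq2$. Let $U_\ell$ be the affine surface
\begin{equation}\label{eq: example}
y^p+sz^q=y+s^{N-m}z.
\end{equation}

\begin{lem}\label{lem: example volume}
The surface $U_\ell$ is birational to a simply connected minimal surface $S_\ell$ of general type, with $K_{S_\ell}^2=O(p^\ell)$.
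\end{lem}

\begin{proof}
Let $\Sigma\to\PP^1$ be the Hirzebruch surface of invariant $m$. Write $D_1$ for the class of a fibre and $D_2$ for the class of a section of square $m$ disjoint from the negative section. Let $\mathbf P\to\Sigma$ be the $\PP^1$-bundle with homogeneous coordinates in the following classes:
\[
s_0,s_1\in D_1,\qquad Z\in D_2,\quad W\in D_2-mD_1,\qquad Y\in D_3,\quad X\in D_3-nD_2.
\]
None of the pairs $(s_0,s_1)$, $(Z,W)$, $(Y,X)$ has a common zero. The classes $D_i$ are base point free. Define $S'\in|D_1+pD_3|$ by
\[
s_0Y^p+s_1Z^qX^p=s_0^{N-nm}YW^{q-n}X^{p-1}+s_1^{N-m}ZW^{q-1}X^p.
\]
The chart $s_0=W=X=1$ is $U_\ell$.

The surface $S'$ is smooth. Where $X=0$, the derivative in $s_0$ is $Y^p\neq0$. Where $X\neq0$ and $W=0$, the derivative in $s_1$ is $Z^qX^p\neq0$. Where $XW\neq0$, the derivatives in $Y$ and $Z$ are unit multiples of powers of $s_0$ and $s_1$, so they do not both vanish. It is also connected, since its class is base point free and big.

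By adjunction, $K_{S'}$ is the restriction of
\[
(m-1)D_1+(q-n-2)D_2+(p-2)\{X=0\}.
\]
Our choice of $b$ makes $q-n-2$ positive. So the first two terms come from an ample class on $\Sigma$, and $K_{S'}$ is big. Its volume is at most
\[
(mD_1+qD_2+pD_3)^2\cdot(D_1+pD_3)=O(m).
\]
Here we use that $D_1^2=0$, that the triple products involving $D_1$ are $O(1)$, and that the other triple products are $O(m)$. Let $S_\ell$ be the minimal model of $S'$.

The generic fibre of $U_\ell$ over the $s$-line is a smooth connected subgroup of dimension $1$ in $\GG_a^2$. It becomes $\GG_a$ over a purely inseparable extension of $k(s)$. Hence there is a dominant purely inseparable rational map $\PP^2\dashrightarrow S_\ell$, and $S_\ell$ is simply connected.
\end{proof}

\begin{lem}\label{lem: example group}
Let $\Omega_\ell$ be the set of words of length $\ell$ in the letters $0,1$ that are concatenations of the blocks $0$ and $1^b$. Then $|\Aut(S_\ell)|\geq p^{|\Omega_\ell|}$.
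\end{lem}

\begin{proof}
Equation \eqref{eq: example} is additive in $(y,z)$. Its solutions in $k(s)^2$ therefore act faithfully on $k(S_\ell)$ by translations, and it suffices to construct $p^{|\Omega_\ell|}$ solutions.

For $\omega\in\Omega_\ell$, let $e(\omega)$ be $c$ times the integer whose expansion in base $p$ is $\omega$. These numbers are distinct. The decomposition of a word into blocks is unique, so moving the first block to the end is a permutation $\rho$ of $\Omega_\ell$. It satisfies
\[
e(\rho\omega)=\begin{cases}p\,e(\omega)&\text{if $\omega$ begins with }0,\\
N-q\,(N-e(\omega))&\text{if $\omega$ begins with }1^b.\end{cases}
\]
For $a_\omega\in k$, put
\[
y=\sum_{\omega=0\cdots}a_\omega s^{e(\omega)},\qquad z=\sum_{\omega=1\cdots}a_\omega s^{e(\omega)-N+m}.
\]
The right side of \eqref{eq: example} is $\sum_\omega a_\omega s^{e(\omega)}$. Since $1+qm=N$, the left side is
\[
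\sum_{\omega=0\cdots}a_\omega^ps^{e(\rho\omega)}+\sum_{\omega=1\cdots}a_\omega^qs^{e(\rho\omega)}.
\]
So \eqref{eq: example} holds if $a_{\rho\omega}$ equals $a_\omega^p$ or $a_\omega^q$, according to the first letter of $\omega$. On a cycle of $\rho$ of length $L$, these conditions reduce to one equation $a^{p^{L'}}=a$ with $L'\geq L$. It has at least $p^L$ solutions, and the cycles are independent.
\end{proof}

\begin{cor}\label{cor: sharp}
With $A(v)$ as in Theorem~\ref{thm: B}, the ratio $\log A(v)/v^{\theta_p}$ lies between two positive constants for all large $v$.
\end{cor}

\begin{proof}
The upper bound is Theorem~\ref{thm: upper}. For the lower bound, the recursion $|\Omega_\ell|=|\Omega_{\ell-1}|+|\Omega_{\ell-b}|$ shows that $|\Omega_\ell|$ is at least a positive constant times $\lambda_p^\ell=(p^\ell)^{\theta_p}$. By Lemma~\ref{lem: example volume}, we can choose $\ell$ with $K_{S_\ell}^2\le v$ and $v=O(p^\ell)$. As $b_1(S_\ell)=0$, Lemma~\ref{lem: example group} concludes the proof.
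\end{proof}

\begin{rmk}
Let $p\geq5$, and pull back $S'\to\PP^1$ along a double cover branched at six general points. The minimal model of the resulting surface is of general type and is fibred over a curve of genus $2$. It still has $K^2=O(p^\ell)$, and it carries all the translations of Lemma~\ref{lem: example group}. Thus the quartic bound stated in \cite{Zho26a} for fibrations over a base of genus at least $2$ requires a further hypothesis on the generic fibre.
\end{rmk}

\end{document}
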